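\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{question}[definition]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\hess}{hess}
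\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title{Convergent Landau-Ginzburg models and logarithmic Frobenius manifolds for projective toric orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every projective toric orbifold, with no condition on the first Chern class, we construct a holomorphic Landau-Ginzburg potential for which the invariant volume form of the torus is a primitive form. Its logarithmic Frobenius manifold is the big quantum cohomology, and the mirror map is the identity. More generally, we show that holomorphic potentials up to volume preserving equivalence are classified by the descendant variables of Gromov-Witten theory. For a toric manifold, the constant terms of the powers of a potential already determine its equivalence class. Finally, the mirror potential can be taken to be a Laurent polynomial if and only if the dimension is one.
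\end{abstract}

\tableofcontents

\section{Introduction}

Givental's mirror \cite{Gi1} of an $n$-dimensional projective toric manifold $X$ is a family $W_0$ of Laurent polynomials on $(\C^*)^n$, with one monomial for each ray of the fan. Reichelt and Sevenheck \cite{RS} made this correspondence into an isomorphism of analytic Frobenius manifolds with logarithmic poles, so that the large radius limit is a point of the base. They assume that $X$ is weak Fano, that is, that $c_1(X)$ is nef. Mann and Reichelt \cite{MR} treat orbifolds under the same hypothesis. Without it, $W_0$ has more than $\dim H^*(X)$ critical points. Even when it holds, the functions considered in \cite{RS} are parameterized by the K\"ahler moduli only, and the other directions of the Frobenius manifold come from the abstract unfolding theorem of \cite{Re}.

Beyond the weak Fano case the known mirror theorems are formal in the variable $z$ of the Brieskorn lattice. Iritani \cite{Ir2} for manifolds, and Coates, Corti, Iritani and Tseng \cite{CCIT2} for stacks, identify the big quantum $\mathcal D$-module with a completed Brieskorn lattice of an unfolding of $W_0$. Chan, Ma and Wen \cite{CMW} construct primitive forms and logarithmic Frobenius manifolds perturbatively from such models. The mirror map converges by \cite{Ir1,CCIT2}, but the mirror isomorphism, and with it the primitive form, is obtained as a power series in $z$ that diverges in general; see also \cite{Ir3}. For $\mathbb P^2$, Gross \cite{Gr} found a simpler picture, building on Barannikov \cite{Ba}: to each finite order, a count of tropical discs deforms $W_0$ in such a way that the form
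\[
\omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}
\]
stays primitive and no mirror map is needed.

We show that this last picture holds, with holomorphic functions, for all projective toric orbifolds. The main result (theorem \ref{theo:main}) provides a holomorphic unfolding $W$ of $W_0$ over a neighborhood of the large radius limit in the full orbifold cohomology of $X$. It is defined on a domain of the torus that exhausts the degenerate fibre as the parameters tend to the limit. The quantum product is the product of functions on the critical locus of $W$, the Poincar\'e pairing is
\[
(\phi,\phi')=\sum_{p\in\Crit(W)}\frac{\partial_\phi W(p)\,\partial_{\phi'}W(p)}{\det\big(x_i\partial_{x_i}x_j\partial_{x_j}W\big)(p)},
\]
and $\omega$ is a primitive form. This removes the weak Fano hypothesis from the mirror theorem of \cite{RS}, and it realizes the whole logarithmic Frobenius manifold by a function and a volume form. Three further results say how far such a $W$ is determined and what it can look like. First, holomorphic unfoldings of $W_0$ up to volume preserving equivalence correspond bijectively to descendant parameters of at most factorial growth that do not involve descendants of the unit (theorem \ref{theo:class}). In particular, $W$ is unique up to this equivalence. Second, if $X$ is a manifold, the constant terms of the powers of an unfolding are a complete invariant (theorem \ref{theo:ct}), so that $W$ is characterized by a single period. Third, $W$ cannot be a Laurent polynomial if $n\geq 2$ (theorem \ref{theo:Laurent}).

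The paper is arranged as follows. Section \ref{sec:B} concerns the $B$-side alone. We prove division theorems with estimates, and we show by a Borel transformation that a divergent series of forms in $z$ can be replaced by one holomorphic form, provided that a single obstruction vanishes (proposition \ref{prop:Borel}). Section \ref{sec:A} recalls the formal mirror theorem and proves the estimates that make this replacement applicable. Section \ref{sec:mirror} contains the classification and the isomorphism of logarithmic Frobenius manifolds. Section \ref{sec:ct} deals with constant terms and Laurent polynomials.

Our input from Gromov-Witten theory is the formal mirror theorem of \cite{CCIT1,CCIT2}, which we state as theorem \ref{theo:CCIT}. The degenerating family of tori and the hypergeometric map $\Loc$ are taken from \cite{Ir2,CCIT2}. For unfoldings by finitely many monomials, estimates of the kind given in proposition \ref{prop:Birkhoff} are due to \cite{Ir1} and \cite[section 7]{CCIT2}. We include a short proof because we need them for arbitrary holomorphic unfoldings. The convergence of toric quantum cohomology itself is known from these papers, and recent work on convergence on the $A$-side includes \cite{Ir4,Mi}. The Borel transformation belongs to the microlocal theory of Gau\ss-Manin systems \cite{Ph}. The use of Moser's argument \cite{Mo} to classify volume forms in the presence of a function is familiar from isolated singularities \cite{Va}, and the idea that descendants are deformations of the potential appears in physics \cite{Lo}.

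Two things are not done here. We do not identify $W$ with a count of holomorphic discs, although for manifolds corollary \ref{cor:period} reduces this to an identity for one period (see question \ref{quest}). We also do not extend the results of \cite{RS} on non-commutative Hodge structures.

\section{Potentials and their Brieskorn lattices}\label{sec:B}

We first describe the toric degeneration on which the potentials live, and a notion of convergence that covers both functions and series in $z$. We then study Brieskorn lattices within this class.

\subsection{Toric data and convergent series}

Let $N=\Z^n$ with $n\ge1$, let $\Sigma$ be a complete simplicial projective fan in $N\otimes\mathbb R$, and let $b_1,\dots,b_m\in N$ be non-zero vectors, one on each ray. These data define a projective toric orbifold $X$ \cite{BCS}. It is a manifold if the $b_i$ in each maximal cone form a basis of $N$. Put $r=m-n$. We identify $H_2(X,\Q)$ with the space of relations $d\in\Q^m$ among the $b_i$. The toric divisors satisfy $D_i\cdot d=d_i$, and $c_1=\sum_iD_i$. A relation $d$ lies in the Mori cone as soon as the $b_i$ with $d_i<0$ span a cone of $\Sigma$.

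Every $k\in N$ has a unique expression $k=\sum_i\Psi_i(k)b_i$ with $\Psi(k)\in\Q^m_{\ge0}$ supported on a cone. Put
\[
|k|=\sum_i\Psi_i(k),\qquad d(k,l)=\Psi(k)+\Psi(l)-\Psi(k+l).
\]
The class $d(k,l)$ lies in the Mori cone, and it vanishes exactly when $k$ and $l$ lie in a common cone. These classes generate a lattice $\Lambda\subset H_2(X,\Q)$, which contains the degrees of all stable maps \cite[section 2.4]{CCIT2}. Choose a basis $p_1,\dots,p_r$ of the dual lattice consisting of nef classes, and write $q^d=\prod_aq_a^{p_a\cdot d}$ and $|d|=\sum_ap_a\cdot d$. Fix $\kappa$ such that $\sum_i|d_i|\le\kappa|d|$ on the Mori cone.

We use parameters $s=(s_1,\dots,s_\ell)$, of which the first $r$ are $q_1,\dots,q_r$. Let $R=\C[[s]]$, with maximal ideal $\fm$. Let $A$ be the ring of power series in $s$ whose coefficients are finite linear combinations of symbols $w_k$, $k\in N$, with the product
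\[
w_kw_l=q^{d(k,l)}w_{k+l}.
\]
The \emph{constant term} $\ct(f)$ is the coefficient of $w_0=1$. We write $A\br t$, $A\br z$, $A\br{z^{\pm1}}$, $R\br z$ and so on for the rings of power series in $s$ whose coefficients are also polynomials, or Laurent polynomials, in the indicated variable.

Let $\theta_1,\dots,\theta_n$ be the $R$-linear derivations $\theta_iw_k=k_iw_k$. A \emph{vector field} is an $n$-tuple $\xi=(\xi_1,\dots,\xi_n)$, and we put $\xi(f)=\sum_i\xi_i\theta_if$ and $\dv\xi=\sum_i\theta_i\xi_i$. Givental's potential is $W_0=\sum_iw_{b_i}$. By \cite{BCS} there is an isomorphism of graded rings
\begin{equation}\label{eq:BCS}
A/(\fm,\theta_1W_0,\dots,\theta_nW_0)\cong H:=H^*_{\mathrm{orb}}(X,\C),\qquad w_k\mapsto\phi_k,
\end{equation}
where $\phi_k$ has complex degree $|k|$ and $\phi_{b_i}=D_i$. Each sector of $H$ is spanned by classes of orbit closures, and up to scalars these are the $\phi_k$ with all $\Psi_i(k)\le1$. Among the corresponding monomials $w_k$ we choose $e_0=1,e_1,\dots,e_{\mu-1}$ whose classes $T_0,\dots,T_{\mu-1}$ form a basis of $H$, with $T_1,\dots,T_r$ spanning the untwisted part $H^2(X,\C)$.

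\begin{definition}
Put $\gamma_j=1/j!$ for $j\ge0$ and $\gamma_j=|j|!$ for $j<0$. For $\rho\ge1$ and $\varepsilon>0$ let
\[
\Big\|\sum c_{\nu kij}\,s^\nu w_kt^iz^j\Big\|_{\rho,\varepsilon}=\sum|c_{\nu kij}|\,\varepsilon^{|\nu|}\rho^{|k|+i+|j|}\gamma_j .
\]
An element of one of the rings above is \emph{convergent} if for every $\rho$ its norm is finite for some $\varepsilon$. For vectors and matrices we add the norms of the entries. A \emph{potential} is an element $W\in A$ with $W\equiv W_0$ modulo $\fm$.
\end{definition}

In every estimate $\rho$ is chosen first and $\varepsilon$ is then taken small enough, so we omit $\varepsilon$ from the notation. The letter $C$ denotes constants that depend only on the data fixed so far. Comparing with binomial coefficients gives
\begin{equation}\label{eq:gamma}
\gamma_{i+j}\le2^{|i|+|j|}\gamma_i\gamma_j,\qquad\text{and}\qquad\gamma_{i+j}\le\gamma_i\gamma_j\quad\text{if }i,j\ge0\text{ or if }j\ge0>i+j .
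\end{equation}
Moreover $|k|+|l|-|k+l|=c_1\cdot d(k,l)$, so that
\begin{equation}\label{eq:monomial}
\|w_kw_l\|_\rho\le(\varepsilon\rho^\kappa)^{|d(k,l)|}\,\|w_k\|_\rho\|w_l\|_\rho .
\end{equation}
Hence $\|fg\|_\rho\le\|f\|_{2\rho}\|g\|_{2\rho}$, and $\|fg\|_\rho\le\|f\|_\rho\|g\|_\rho$ if no negative powers of $z$ occur. The norm of a convergent series that vanishes modulo $\fm$ tends to zero with $\varepsilon$. It follows that the convergent series form a ring, in which elements $\equiv1$ modulo $\fm$ without negative powers of $z$ are invertible. Convergence is also preserved by the derivations $\theta_i,\partial_{s_j},\partial_t$, by integration in $t$, by substituting a convergent element of $A\br t$ for $t$, and by substituting convergent elements of $\fm$ for the $s_j$ with $j>r$.

These notions have the following geometric meaning. The algebra $\bigoplus_k\C[s]w_k$ is finitely generated, and defines a flat family $\cY\to\C^\ell$ of affine varieties. Outside $Z=\{q_1\cdots q_r=0\}$ the fibres are tori. Their coordinates $x_i$ are the $w_k$ for the standard basis of $N$, each $w_k$ is $x^k$ times a Laurent monomial in $q$, and $\theta_i=x_i\partial_{x_i}$. Thus $d(\iota_\xi\omega)=(\dv\xi)\,\omega$. Since $|w_k|=\prod_i|w_{b_i}|^{\Psi_i(k)}$ on $\cY$, a convergent element of $A$ is holomorphic on
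\[
U_{\rho,\varepsilon}=\{|s_j|<\varepsilon,\ |w_{b_i}|<\rho\}\subset\cY
\]
for every $\rho$ and small $\varepsilon$, that is, on a neighborhood of the entire central fibre. A convergent element of $A\br z$, on the other hand, may have coefficients of $z^j$ that grow like $j!$.

\subsection{Coordinate changes}

For a vector field $\xi$ with entries in $\fm A\br t$ put
\[
\chi_\xi(w_k)=w_k\exp\Big(\sum_ik_i\xi_i\Big),\qquad\chi_\xi(\omega)=\det(\delta_{ij}+\theta_i\xi_j)\,\omega .
\]
This is the pull-back by $x_i\mapsto x_i\exp(\xi_i)$, with $s$ and $t$ fixed. We call $\chi_\xi$ a \emph{coordinate change}, and we call it convergent if $\xi$ is. We have $\chi_\eta\chi_\xi=\chi_{\eta+\chi_\eta(\xi)}$.

Fix $\delta>0$ with $\exp(2\delta\sum_i|k_i|)\le2^{|k|}$ for all $k$. For convergent $f\in A\br t$, the map $\xi\mapsto\chi_\xi(f)$ is analytic on the ball $\|\xi\|_\rho<2\delta$ of the Banach space defined by $\|\cdot\|_\rho$, and it is bounded there by $\|f\|_{2\rho}$. By Cauchy's inequality,
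\begin{equation}\label{eq:Lip}
\|\chi_\xi(f)\|_\rho\le\|f\|_{2\rho},\qquad\|\chi_\xi(f)-\chi_\eta(f)\|_\rho\le\delta^{-1}\|f\|_{2\rho}\|\xi-\eta\|_\rho\qquad\text{for }\|\xi\|_\rho,\|\eta\|_\rho\le\delta .
\end{equation}
We shall solve several equations by iterations that contract both $\fm$-adically and, by \eqref{eq:Lip}, for each norm $\|\cdot\|_\rho$. All these limits agree coefficientwise, so the formal solution is convergent. The equation $\eta=-\chi_\eta(\xi)$ for the inverse of $\chi_\xi$ is a first example. It shows that coordinate changes form a group, and that the convergent ones form a subgroup.

\begin{lemma}\label{lem:Moser}
Let $g_0,g_1\in1+\fm A$, and suppose that $g_1-g_0=\dv\beta$ with $\beta\in(\fm A\br t)^n$. Then there is a coordinate change with $\chi_\xi(g_1\omega)=g_0\omega$. It is convergent if $g_0,g_1,\beta$ are. If $\beta$ is independent of $t$, or vanishes at $t=W$ for some potential $W$, then the same holds for $\xi$.
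\end{lemma}
\begin{proof}
Put $g_u=g_0+u(g_1-g_0)$ and $\eta_u=-\beta/g_u$ for $u\in[0,1]$. Solve $\xi_u=\int_0^u\chi_{\xi_{u'}}(\eta_{u'})\,du'$ by iteration, starting from $0$. By \eqref{eq:Lip} the solution is convergent if the data are, and the last two properties of $\beta$ pass to all iterates. We have $\frac d{du}\chi_{\xi_u}=\chi_{\xi_u}\circ\eta_u$ on functions. Cartan's formula therefore gives
\[
\tfrac d{du}\,\chi_{\xi_u}(g_u\omega)=\chi_{\xi_u}\big((g_1-g_0+\dv(g_u\eta_u))\,\omega\big)=0 ,
\]
and $\xi=\xi_1$ has the required property.
\end{proof}

To solve equations for the divergence we use the linear operator $h$ given by $h(1)=0$ and $h(w_k)=(\sum_ik_i^2)^{-1}(k_1,\dots,k_n)\,w_k$ for $k\ne0$. It does not increase norms, and
\begin{equation}\label{eq:h}
\dv h(f)=f-\ct(f).
\end{equation}

\subsection{Brieskorn lattices}

\begin{definition}
Let $W$ be a potential. The elements $z\dv\xi+\xi(W)$ with $\xi\in A\br z^n$ are called \emph{exact}. The \emph{Brieskorn lattice} $G_W$ is the quotient of $A\br z$ by the exact elements. We regard $[f]\in G_W$ as the class of the form $f\omega$. The \emph{Jacobian algebra} is $\Jac(W)=G_W/zG_W=A/(\theta_1W,\dots,\theta_nW)$.
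\end{definition}

Put $\partial_a=q_a\partial_{q_a}$ for $a\le r$ and $\partial_j=\partial_{s_j}$ for $j>r$. We lift these derivations to $A$ by $\partial_aw_k=(\tilde p_a\cdot\Psi(k))w_k$, where $\tilde p_a$ is an extension of $p_a$ to $\Q^m$, and by $\partial_jw_k=0$ for $j>r$. The Gau\ss-Manin connection on $G_W$ is given by
\[
z\nabla_j=z\partial_j+\partial_jW\quad(1\le j\le\ell),\qquad z^2\nabla_z=z^2\partial_z-W .
\]
It does not depend on the choice of the $\tilde p_a$.

\begin{proposition}\label{prop:division}
Let $W$ be a potential.
\begin{enumerate}
\item Every $f\in A\br z$ can be written as $f=\sum_\alpha c_\alpha e_\alpha+z\dv\xi+\xi(W)$, with $c_\alpha\in R\br z$ and $\xi\in A\br z^n$ depending $R\br z$-linearly on $f$. If $W$ and $f$ are convergent, so are $c_\alpha$ and $\xi$.
\item There are $y_\alpha\in\fm$ and a coordinate change $\chi$, independent of $t$, such that
\[
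\chi(W)=F_y:=W_0+\sum_{\alpha=0}^{\mu-1}y_\alpha e_\alpha .
\]
If $W$ is convergent, so are $y_\alpha$ and $\chi$.
\end{enumerate}
\end{proposition}

Both parts rest on a division by the Jacobian ideal that does not decrease the radius $\rho$.

\begin{lemma}\label{lem:division}
There are $R$-linear maps $\sC:A\to\bigoplus_\alpha Re_\alpha$ and $\sD:A\to A^n$ with $f=\sC f+(\sD f)(W)$. If $W$ is convergent, then for every $\rho_0$ and all small $\varepsilon$ we have $\|\sC f\|_\rho\le C\|f\|_\rho$ and $\|\sD f\|_\rho\le C\rho^{-1}\|f\|_\rho$ for $1\le\rho\le\rho_0$.
\end{lemma}
\begin{proof}
We first work modulo $\fm$. Suppose that $\Psi_i(k)>1$. Choose a maximal cone $\sigma$ containing $k$, and a constant vector field $\xi$ with $\xi\cdot b_j=\delta_{ij}$ for $b_j\in\sigma$. Then
\[
w_k=w_{k-b_i}\,\xi(W_0)-\sum_{b_j\notin\sigma}(\xi\cdot b_j)\,w_{k-b_i}w_{b_j}.
\]
Modulo $\fm$, each product in the last sum is either zero or a monomial $w_{k'}$ with $|k'|=|k|$ for which the support of $\Psi(k')$ is strictly larger than that of $\Psi(k)$. After at most $n$ rounds only monomials with all $\Psi_i\le1$ remain. There are finitely many of these, and we decompose each of them homogeneously by \eqref{eq:BCS}. This defines $\sC_0w_k$ and $\sD_0w_k$, homogeneous of degrees $|k|$ and $|k|-1$, and the sum of the absolute values of their coefficients is bounded independently of $k$. The $R$-linear extensions $\sC_0,\sD_0$ therefore satisfy the stated estimates.

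The error $\mathsf Ef=\sC_0f+(\sD_0f)(W)-f$ lies in $\fm A$. If $W$ is convergent, \eqref{eq:monomial} bounds the operator norm of $\mathsf E$ by $C(\varepsilon\rho_0^\kappa+\sum_i\|\theta_i(W-W_0)\|_{\rho_0})$, which is less than $1/2$ for small $\varepsilon$. Take $\sC=\sC_0(1+\mathsf E)^{-1}$ and $\sD=\sD_0(1+\mathsf E)^{-1}$.
\end{proof}

\begin{proof}[Proof of the proposition]
1. Modulo $\fm$ the operator $\dv\sD$ lowers degrees by one. It is therefore locally nilpotent modulo every power of $\fm$, and $g=\sum_{j\ge0}(-z\dv\sD)^jf$ belongs to $A\br z$. We have
\[
f=g+z\dv\sD g=\sC g+z\dv\sD g+(\sD g)(W),
\]
so it remains to estimate $g$. For $\rho'<\rho''$ we have $\|\dv\xi\|_{\rho'}\le C\|\xi\|_{\rho''}/\log(\rho''/\rho')$. Passing from $2\rho$ to $\rho$ in $j$ steps of equal ratio, and using $j^j\le3^jj!$, we obtain for $f'\in A$
\[
\|(\dv\sD)^jf'\|_\rho\le(C/\rho)^j\,j!\,\|f'\|_{2\rho}.
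\]
Hence $\|g\|_{\rho_1}\le\sum_j(C\rho_1/\rho)^j\|f\|_{2\rho}$ for $\rho\ge\rho_1$. This is finite if $\rho$ is large compared with $\rho_1$.

2. Let $\sC,\sD$ be the operators for $W_0$, and put $\mathsf N(\xi)=\chi_\xi(W)-W_0-\xi(W_0)$. If $\xi=-\sD\mathsf N(\xi)$, then $\chi_\xi(W)=W_0+\sC\mathsf N(\xi)$, as desired. Now $\mathsf N(\xi)$ is the sum of $\chi_\xi(W-W_0)$ and an analytic function of $\xi$ that vanishes to second order at $0$. So $-\sD\mathsf N$ is an $\fm$-adic contraction of $(\fm A)^n$. If $W$ is convergent, then by \eqref{eq:Lip} it is also a contraction of a small ball for $\|\cdot\|_\rho$, once $\varepsilon$ is small.
\end{proof}

\subsection{Borel transformation}

The following transformation turns factorially divergent series into holomorphic functions. Fix a potential $W$, and put
\[
B:A\br z\longrightarrow A\br t,\qquad B\Big(\sum_jf_jz^j\Big)=\sum_jf_j\frac{(W-t)^j}{j!}.
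\]
This is the isometry $z^j\mapsto t^j/j!$ followed by the involution $t\mapsto W-t$. Hence $B$ is bijective, it maps the multiples of $z$ onto the series that vanish at $t=W$, and it preserves convergence if $W$ is convergent. We also put
\[
\pi_W(f)=\ct(fe^{W/z})=\sum_{l\ge0}\frac{\ct(fW^l)}{l!\,z^l}\in R\br{z^{\pm1}}.
\]
The sum makes sense because $\ct(w_kW_0^l)$ involves only monomials $q^d$ with $c_1\cdot d=|k|+l$.

\begin{proposition}\label{prop:Borel}
\begin{enumerate}
\item We have $B(z\dv\xi+\xi(W))=\dv B(z\xi)$. Thus $f$ is exact if and only if $Bf$ is the divergence of a vector field that vanishes at $t=W$.
\item Let $f\in1+\fm A\br z$ satisfy $\pi_W(f)=1+O(z^{-1})$. Then there is $g\in1+\fm A$ with $\ct(g)=1$ and $[g]=[f]$ in $G_W$. If $W$ and $f$ are convergent, so is $g$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first part is the Leibniz rule. For the second, expand the powers of $W-t$. If $\pi_W(f)=\sum_{i\in\Z}\pi_iz^i$, this gives $\ct(Bf)=\sum_{i\ge0}\pi_i(-t)^i/i!$, which equals $1$ by hypothesis. By \eqref{eq:h}, the vector field $\beta=h(\partial_tBf)$ has divergence $\partial_tBf$. For any vector field $\beta$ depending on $t$ we have
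\begin{equation}\label{eq:int}
\dv\int_W^t\beta\,dt=\int_W^t\dv\beta\,dt-\beta|_{t=W}(W).
\end{equation}
Consequently
\[
g:=Bf-\dv\int_W^t\beta\,dt=f_0+\beta|_{t=W}(W)
\]
does not depend on $t$. Then $Bg=g$, so $f-g$ is exact by part 1. The remaining properties can be read off from the two expressions for $g$.
\end{proof}

\section{Hypergeometric series and the quantum $\mathcal D$-module}\label{sec:A}

The link between Brieskorn lattices and quantum cohomology is a hypergeometric series with values in $H$. We recall it together with the formal mirror theorem, and then show that all objects in that theorem are convergent in the sense of section \ref{sec:B}.

\subsection{The $I$-function of a potential}

Following \cite{CCIT2}, define a continuous $R\br{z^{\pm1}}$-linear map $\Loc:A\br{z^{\pm1}}\to H\otimes R\br{z^{\pm1}}$ by
\begin{equation}\label{eq:Loc}
\Loc(w_k)=\sum_\lambda q^{\Psi(k)+\lambda}\prod_{i=1}^m\frac{\prod_{c\le0,\ c-\lambda_i\in\Z}(D_i+cz)}{\prod_{c\le\lambda_i,\ c-\lambda_i\in\Z}(D_i+cz)}\ \phi_{k+\sum_i\lceil\lambda_i\rceil b_i}.
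\end{equation}
The sum is over the $\lambda\in\Q^m$ with $k+\sum_i\lambda_ib_i=0$ for which the $b_i$ with $\lambda_i\notin\Z$ span a cone. The last factor is the unit class of one of the finitely many sectors of $X$. A term vanishes unless the $b_i$ with $\lambda_i\notin\Z_{\ge0}$ span a cone, and in that case $\Psi(k)+\lambda\in\Lambda$ lies in the Mori cone. For a potential $W$ we put
\[
\Loc_W(f)=\Loc\big(fe^{(W-W_0)/z}\big),\qquad I_W=\Loc_W(1).
\]
Let $\Gr\in\End(H)$ be multiplication by the complex degree, and put $p_j=0$ for $j>r$.

\begin{lemma}\label{lem:Loc}
\begin{enumerate}
\item $\Loc_W$ vanishes on exact elements. It transforms $z\nabla_j$ into $z\partial_j+p_j$, and $z^2\nabla_z$ into $z^2\partial_z+z\Gr-c_1$. Its $T_0$-component is $\pi_W$.
\item We have $\Loc_W(e_\alpha)\equiv T_\alpha$ modulo $\fm$. The $[e_\alpha]$ form a basis of $G_W$ over $R\br z$, and $\Loc_W$ is injective on $G_W$.
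\item If $\chi$ is a coordinate change independent of $t$ and $\chi(f\omega)=f'\omega$, then $\Loc_{\chi(W)}(f')=\Loc_W(f)$.
\item If $W$ and $f$ are convergent, so is $\Loc_W(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. By conjugating with $e^{(W-W_0)/z}$ we may assume $W=W_0$. Shifting $\lambda_i$ by one shows that $\Loc(w_{b_i}w_k)$ is obtained from \eqref{eq:Loc} by multiplying the term of index $\lambda$ by $D_i+\lambda_iz$. The first assertion follows, since $\sum_i(\xi\cdot b_i)(D_i+\lambda_iz)=-z\,\xi\cdot k$ for constant $\xi$. The same rule gives the formula for $z\nabla_j$. It also gives the one for $z^2\nabla_z$, because $z\partial_z+\Gr$ multiplies the term of index $\lambda$ by $-\sum_i\lambda_i$. Only the $\lambda\in\Z^m_{\ge0}$ contribute to the $T_0$-component, and they give the multinomial expansion of $\ct(w_ke^{W_0/z})$.

2. Modulo $\fm$ only the term $\lambda=-\Psi(k)$ survives, and it equals $\phi_k$ if all $\Psi_i(k)\le1$. So the $\Loc_W(e_\alpha)$ form a basis of $H\otimes R\br{z^{\pm1}}$. The $[e_\alpha]$ generate $G_W$ by proposition \ref{prop:division}.

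3. Write $\chi=\chi_\xi$. Then $\frac d{du}\chi_{u\xi}=\eta_u\circ\chi_{u\xi}$, where the vector field $\eta_u$ is determined by $\eta_u+u\,\eta_u(\xi)=\xi$. By Cartan's formula, $\chi(fe^{W/z}\omega)-fe^{W/z}\omega=d(e^{W_0/z}\iota_\beta\omega)$ for some $\beta\in A\br{z^{\pm1}}^n$. As in part 1, $\Loc$ kills $z\dv\beta+\beta(W_0)$.

4. Consider a non-zero term of \eqref{eq:Loc}, and put $d=\Psi(k)+\lambda$ and $n_i=\lceil\lambda_i\rceil$. Its $i$-th factor is $z^{-n_i}P_i(D_i/z)$, where $P_i(u)$ is $\prod_{0<c\le\lambda_i}(u+c)^{-1}$ or $\prod_{\lambda_i<c\le0}(u+c)$, a product of $|n_i|$ factors. The $\lambda_i$ have bounded denominators. Hence $|P_i(u)|\le C^{|n_i|}\gamma_{n_i}$ on a fixed small disc around $0$, and its Taylor coefficients of order at most $n$ are bounded by $C^{1+|n_i|}\gamma_{n_i}$. The term involves only powers $z^j$ with $|j+\sum_in_i|\le n$. For these, \eqref{eq:gamma} gives $\gamma_j\le C^{1+\sum|n_i|}\prod_i\gamma_{-n_i}$. Since $\gamma_{n_i}\gamma_{-n_i}=1$ and $\sum_i|n_i|\le m+|k|+\kappa|d|$, the norm of the term is at most $\varepsilon^{|d|}(C\rho)^{C(1+|k|+|d|)}$.

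Summing over $d$, we find for each $\rho$ a $\rho'$ such that $\|\Loc(w_k)\|_\rho\le\rho'^{\,1+|k|}$ for all $k$ and small $\varepsilon$. Therefore $\Loc$ preserves convergence. Finally, $e^{(W-W_0)/z}$ is convergent, as its norm is at most $\sum_l(\rho\|W-W_0\|_\rho)^l$.
\end{proof}

\subsection{Quantum cohomology and the formal mirror theorem}

Let $(\cdot,\cdot)$ be the orbifold Poincar\'e pairing and $(T^\alpha)$ the dual basis. For $\tau=\sum_\alpha\tau^\alpha T_\alpha\in H\otimes\fm$, let $\star$ be the big quantum product at $\tau$ with Novikov variables $q$, and let $E=c_1+\sum_\alpha(1-\deg T_\alpha)\tau^\alpha T_\alpha$ be the Euler field. The fundamental solution $S=S(\tau)\in\End(H)\otimes R\br{z^{-1}}$ is defined by
\[
(S\phi,\phi')=(\phi,\phi')+\sum_{d,l}\frac{q^d}{l!}\Big\langle\phi,\tau,\dots,\tau,\frac{\phi'}{z-\psi}\Big\rangle_{0,l+2,d}.
\]
We use its standard properties \cite{Gi2,CCIT2}. We have $S=1+O(z^{-1})$, $S\,T_0=T_0+\tau/z+O(z^{-2})$ and $S(-z)^*S(z)=1$, where $*$ is the adjoint. If $q$ and $\tau$ are regarded as independent variables, then
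\begin{equation}\label{eq:S}
\begin{gathered}
z\partial_{\tau^\alpha}S=S\circ(T_\alpha\star),\qquad(zq_a\partial_{q_a}+p_a)S=S\circ(p_a\star),\\
(z^2\partial_z+z\Gr-c_1)\circ S=S\circ(z^2\partial_z+z\Gr-E\star).
\end{gathered}
\end{equation}

Write $[\cdot]_+$, $[\cdot]_-$ and $[\cdot]_0$ for the parts of a series with non-negative, negative and zero powers of $z$. To a pair $(\tau,v)$ with $\tau\in H\otimes\fm$ and $v\in T_0+H\otimes\fm R\br z$ we attach the \emph{descendant parameter}
\[
\btau=[zS(\tau)v]_+-zT_0\in H\otimes\fm R\br z .
\]
This relation is equivalent to $zv=[S(\tau)^{-1}(zT_0+\btau)]_+$, that is, to
\begin{equation}\label{eq:desc}
\tau=[S(\tau)^{-1}\btau]_0,\qquad v=z^{-1}[S(\tau)^{-1}(zT_0+\btau)]_+ .
\end{equation}
For given $\btau$ the first equation has a unique solution $\tau$, by $\fm$-adic iteration. So $(\tau,v)\mapsto\btau$ is a bijection, compatible with reduction modulo powers of $\fm$.

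\begin{theorem}[Coates, Corti, Iritani, Tseng]\label{theo:CCIT}
Let $W$ be a potential, and put $\btau_W=[zI_W]_+-zT_0$.
\begin{enumerate}
\item The series $zI_W$ lies on Givental's cone:
\begin{equation}\label{eq:cone}
zI_W=zT_0+\btau_W(z)+\sum_{d,l,\alpha}\frac{q^d}{l!}\Big\langle\btau_W(-\psi),\dots,\btau_W(-\psi),\frac{T_\alpha}{z-\psi}\Big\rangle_{0,l+1,d}T^\alpha .
\end{equation}
Equivalently, $I_W=S(\tau_W)v_W$, where $(\tau_W,v_W)$ is the pair that corresponds to $\btau_W$.
\item The pairing $P(f,g)=\big(\Loc_W(f)(-z),\Loc_W(g)(z)\big)$ on $G_W$ is the higher residue pairing. In particular, with $\hess W=\det(\theta_i\theta_jW)$,
\begin{equation}\label{eq:trace}
P(\hess W,f)|_{z=0}=\tr_{\Jac(W)/R}(f).
\end{equation}
\end{enumerate}
\end{theorem}

We indicate how this is obtained from the literature. Both statements can be checked modulo powers of $\fm$, so one may assume that $W-W_0$ is a finite sum of monomials $w_k$ with independent coefficients. Then $zI_W$ is the extended $I$-function, and part 1 is the non-equivariant limit of \cite[theorem 31]{CCIT1}. Its second form is the description of the cone in \cite{Gi2}; see also \cite[theorem 4.28]{CCIT2}. Part 2 is the non-equivariant limit of \cite[theorem 6.11]{CCIT2}. The equivariant pairing at $z=0$ is the sum of $fg/\hess W$ over the critical points of the equivariant potential. This gives the trace formula in the equivariant Jacobian algebra, and \eqref{eq:trace} follows on setting the equivariant parameters to zero.

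Apply part 1 to $W+s'f$, with a new parameter $s'$, and differentiate at $s'=0$. By \eqref{eq:S}, the map $S(\tau_W)^{-1}\Loc_W$ produces no negative powers of $z$. By lemma \ref{lem:Loc}, 2., it is an isomorphism
\[
\Theta_W:=S(\tau_W)^{-1}\Loc_W:G_W\longrightarrow H\otimes R\br z .
\]
It takes $P$ to the pairing $(v(-z),v'(z))$. In particular $P$ is a perfect pairing with values in $R\br z$.

\subsection{Convergence of the Birkhoff factorization}

We regard $\Loc_W$ and $\Theta_W$ as matrices with respect to the bases $(e_\alpha)$ and $(T_\alpha)$.

\begin{proposition}\label{prop:Birkhoff}
\begin{enumerate}
\item If $W$ is convergent, then so are $S(\tau_W)$, $\tau_W$, $\Theta_W$ and $\Theta_W^{-1}$.
\item The map $(q,y)\mapsto(q,\tau_{F_y})$ is a biholomorphic germ, and $S(\tau)$ is convergent as a series in the parameters $(q,\tau)$.
\item If $\btau$ is convergent, then so is the corresponding pair $(\tau,v)$.
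\end{enumerate}
\end{proposition}
\begin{proof}
1. The matrix $\Phi=\Loc_W=S\Theta_W$ is convergent by lemma \ref{lem:Loc}, and $\Phi\equiv1$ modulo $\fm$. The convergent matrix $\Xi=\Phi(-z)^*\Phi(z)=\Theta_W(-z)^*\Theta_W(z)$ has no negative powers of $z$, so its inverse is convergent. Therefore $\Phi^{-1}=\Xi^{-1}\Phi(-z)^*$ is convergent as well.

Write $S=1+S_-$. Since $\Phi^{-1}S=\Theta_W^{-1}$ has no negative powers of $z$, we have $S=\Phi[\Phi^{-1}S]_+$. Taking negative parts gives
\[
S_-=\big[\Phi[\Phi^{-1}]_+\big]_-+\mathsf K(S_-),\qquad\mathsf K(Y)=\big[(\Phi-1)\,[(\Phi^{-1}-1)Y]_+\big]_- .
\]
The second inequality in \eqref{eq:gamma} shows that $\|[YY']_-\|_\rho\le\|Y\|_\rho\|Y'\|_1$ whenever $Y'=[Y']_+$. So for $\rho\ge2$ and small $\varepsilon$,
\[
\|\mathsf K(Y)\|_\rho\le\|\Phi-1\|_\rho\,\|\Phi^{-1}-1\|_2\,\|Y\|_2\le\tfrac12\|Y\|_\rho .
\]
The operator $\mathsf K$ also raises the $\fm$-adic order. Hence $S_-$ is the sum of its Neumann series, and it is convergent. The claims on $\tau_W$, on $\Theta_W=S(-z)^*\Phi$ and on $\Theta_W^{-1}=\Phi^{-1}S$ follow.

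2. Apply part 1 to $F_y$, with parameters $(q,y)$. At $q=0$ we have $I_{F_y}=T_0+z^{-1}\sum_\alpha y_\alpha T_\alpha+O(y^2)$, so $\tau_{F_y}=\sum_\alpha y_\alpha T_\alpha+O(y^2)$. Now invert this map and substitute into $S(\tau_{F_y})$.

3. By part 2, $[S(\tau)^{-1}\btau]_0$ is a holomorphic function of $(s,\tau)$, and it vanishes for $s=0$. Apply the implicit function theorem to \eqref{eq:desc}.
\end{proof}

\section{The mirror correspondence}\label{sec:mirror}

We can now classify potentials by their descendant parameters. The mirror of big quantum cohomology is the class for which the descendant parameter does not involve $z$.

\subsection{Classification of potentials}

\begin{definition}
Two potentials $W,W'$ are \emph{equivalent} if there is a coordinate change $\chi$, possibly depending on $t$, such that $\chi(\omega)=\omega$ and $\chi(W'-t)$ is a multiple of $W-t$. They are \emph{analytically equivalent} if they are convergent and $\chi$ can be chosen convergent.
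\end{definition}

The cofactor of $W-t$ is $\equiv1$ modulo $\fm$ and hence a unit, so these are equivalence relations. Geometrically, each level set $\{W=t\}$ is carried to $\{W'=t\}$ by a volume preserving map that depends holomorphically on $t$.

\begin{theorem}\label{theo:class}
Let $X$ be a projective toric orbifold. The map $W\mapsto\btau_W$ induces a bijection from the set of equivalence classes of potentials onto the set of those $\btau\in H\otimes\fm R\br z$ whose $T_0$-component does not depend on $z$. It also induces a bijection from the set of analytic equivalence classes of convergent potentials onto the set of convergent such $\btau$.
\end{theorem}

By \eqref{eq:cone}, the series $I_W$ of holomorphic potentials thus run through the generating functions of genus zero descendant invariants at all these $\btau$.

\begin{proof}
The $T_0$-component of $I_W$ is $\pi_W(1)=1+\ct(W)z^{-1}+\cdots$, so that of $\btau_W$ is $\ct(W)$. If $W$ is convergent, so is $\btau_W$, by lemma \ref{lem:Loc}. Recall also that $\btau_W$ and $I_W$ determine each other.

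\emph{Equivalent potentials have the same $I$-function.} Let $\chi_\xi$ be an equivalence, and put $\bar\xi=\xi|_{t=W}$. Then $\chi_{\bar\xi}(W')=W$. Consider the $n$-form $\bigwedge_i(d\log x_i+d\xi_i)$, where $d$ now includes the derivative in $t$. Since $\chi_\xi(\omega)=\omega$, it equals $\omega+dt\wedge\iota_\beta\omega$ for some vector field $\beta$. It is closed, so $\dv\beta=0$. Restricting it to $t=W$ gives
\[
\chi_{\bar\xi}(\omega)=\big(1+\beta|_{t=W}(W)\big)\,\omega .
\]
The function $\beta|_{t=W}(W)$ is exact, by \eqref{eq:int} and proposition \ref{prop:Borel}, 1. Hence $I_{W'}=I_W$ by lemma \ref{lem:Loc}, 3.

\emph{Surjectivity.} Let $\btau$ be given, with corresponding pair $(\tau,v)$. By proposition \ref{prop:Birkhoff}, 2., there are $y_\alpha\in\fm$ such that $F=F_y$ has $\tau_F=\tau$. Let $f=\sum_\alpha c_\alpha e_\alpha$ represent $\Theta_F^{-1}(v)$. Then $f\equiv1$ modulo $\fm$ and $\Loc_F(f)=S(\tau)v$. The $T_0$-component of this identity, together with the hypothesis on $\btau$, gives $\pi_F(f)=1+O(z^{-1})$. By proposition \ref{prop:Borel} we can replace $f$ by some $g\in1+\fm A$ with $\ct(g)=1$. Then $g-1=\dv h(g-1)$, so lemma \ref{lem:Moser} yields a coordinate change, independent of $t$, with $\chi(g\omega)=\omega$. The potential $W=\chi(F)$ satisfies
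\[
I_W=\Loc_F(g)=\Loc_F(f)=S(\tau)v .
\]
If $\btau$ is convergent, then $\tau,v,y,f$ are convergent by proposition \ref{prop:Birkhoff}, and hence so are $g$, $\chi$ and $W$.

\emph{Injectivity.} Suppose that $I_W=I_{W'}$. By proposition \ref{prop:division}, 2., there are coordinate changes with $\chi(W)=F_y$ and $\chi'(W')=F_{y'}$. Write $\chi(\omega)=g\omega$ and $\chi'(\omega)=g'\omega$. From
\[
I_W=\Loc_{F_y}(g)=S(\tau_{F_y})\,\Theta_{F_y}(g)
\]
and the uniqueness of $(\tau_W,v_W)$ we get $\tau_{F_y}=\tau_W$. The same holds for $W'$, so $y=y'$. Put $F=F_y$. Now $\Loc_F(g'-g)=0$, so the coefficients $c_\alpha$ in proposition \ref{prop:division}, 1., vanish for $g'-g$. Thus $g'-g=z\dv\xi+\xi(F)$ with $\xi\equiv0$ modulo $\fm$. The Borel transformation for $F$ turns this into $g'-g=\dv\beta$, where $\beta=B(z\xi)$ vanishes at $t=F$. Lemma \ref{lem:Moser} gives a coordinate change $\chi''$ with $\chi''(g'\omega)=g\omega$ that is the identity modulo $F-t$. Then $\chi^{-1}\chi''\chi'$ preserves $\omega$ and maps $W'-t$ to a multiple of $W-t$. If $W$ and $W'$ are convergent, so is every object in this argument.
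\end{proof}

\noindent\textbf{Remark:} The dependence on $t$ cannot be dropped from the definition of equivalence. For $n=1$, a volume preserving coordinate change independent of $t$ only rescales $x$. But the substitution $x\mapsto xe^{qt}$ makes $W_0$ equivalent to a potential $W_0+qW_0\,\theta_1W_0+\cdots$, which is not a rescaling of $W_0$.

\subsection{Logarithmic Frobenius structures}

Let $\cM$ be the germ $(\C^\mu,0)$ whose coordinates $s$ are $q_1,\dots,q_r$ and the $\tau^\alpha$ with $\alpha\notin\{1,\dots,r\}$. Put $\tau=\sum_{\alpha\notin\{1,\dots,r\}}\tau^\alpha T_\alpha$. Sending $p_a$ to $q_a\partial_{q_a}$, and $T_\alpha$ to $\partial_{\tau^\alpha}$ for these $\alpha$, defines an isomorphism $\phi\mapsto\partial_\phi$ from $H\otimes\cO_\cM$ onto the sheaf of vector fields that are logarithmic along $Z$. The quantum product, the Poincar\'e pairing, the unit and the Euler field make $(\cM,Z)$ a logarithmic Frobenius manifold in the sense of \cite{Re}. This means a Frobenius structure on $\cM\setminus Z$ whose tensors extend to logarithmic vector fields, the metric remaining non-degenerate. Its first structure connection, the \emph{quantum $\mathcal D$-module}, is $H\otimes R\br z$ with the operators $z\partial_\phi+\phi\star$ and $z^2\partial_z+z\Gr-E\star$.

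\begin{definition}
A potential $W$ over $\cM$ is \emph{flat} if $I_W$ equals the big $J$-function $S(\tau)T_0$.
\end{definition}

We grade our rings by $\deg w_k=|k|$, $\deg q^d=c_1\cdot d$, $\deg\tau^\alpha=\deg y_\alpha=1-\deg T_\alpha$ and $\deg z=\deg t=1$.

\begin{theorem}\label{theo:main}
Every projective toric orbifold $X$ has a convergent flat potential, which can be chosen homogeneous of degree one. It is unique up to analytic equivalence, and every formal flat potential is equivalent to it. Any convergent flat potential $W$ has the following properties.
\begin{enumerate}
\item The relative critical space $\Crit(W)=\{\theta_1W=\dots=\theta_nW=0\}$ is finite and flat of degree $\mu$ over $\cM$. The Kodaira-Spencer map $\phi\mapsto\partial_\phi W|_{\Crit(W)}$ is an isomorphism from $(H\otimes\cO_\cM,\star)$ onto its algebra of functions, and it sends $E$ to $W$.
\item For general $s\in\cM\setminus Z$ the $\mu$ critical points are non-degenerate, and
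\[
(\phi,\phi')=\sum_p\frac{\partial_\phi W(p)\,\partial_{\phi'}W(p)}{\hess W(p)} .
\]
\item The form $\omega$ is primitive: the map $\phi\mapsto z\nabla_\phi[1]$ is an isomorphism from the quantum $\mathcal D$-module with its pairing onto $(G_W,\nabla,P)$. It identifies the convergent sections with the classes of convergent elements.
\end{enumerate}
Thus $(W,\omega)$ defines a logarithmic Frobenius structure on $(\cM,Z)$, and this structure is equal to the big quantum cohomology of $X$.
\end{theorem}
\begin{proof}
Flatness means that $\btau_W=\tau$. Existence and uniqueness are therefore contained in theorem \ref{theo:class}. Every step in the proof of surjectivity respects the grading, so the potential constructed there is homogeneous.

We prove 3.\ first. By lemma \ref{lem:Loc}, 1., and \eqref{eq:S}, the isomorphism $\Theta_W$ takes the Gau\ss-Manin connection to the quantum connection. It respects the pairings, and flatness says that $\Theta_W[1]=T_0$. Hence
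\begin{equation}\label{eq:KS}
\Theta_W(z\nabla_\phi[1])=\Theta_W[\partial_\phi W]=\phi,\qquad\Theta_W[W]=-\Theta_W(z^2\nabla_z[1])=E .
\end{equation}
The statement on convergence follows from propositions \ref{prop:division}, 1., and \ref{prop:Birkhoff}, 1.

Modulo $z$, the operator $z\nabla_\phi$ is multiplication by $\partial_\phi W$. So $\Theta_W$ induces a ring isomorphism $\Jac(W)\to(H\otimes R,\star)$, and by \eqref{eq:KS} its inverse is the Kodaira-Spencer map. By \eqref{eq:BCS}, the intersection of $\Crit(W)$ with the central fibre of $\cY$ is the spectrum of the local algebra $H$. As $U_{\rho,\varepsilon}$ is relatively compact in $\cY$, it follows that for every $\rho$ and small $\varepsilon$ the space $\Crit(W)\cap U_{\rho,\varepsilon}$ is finite over the base. The $\fm$-adic completion of its algebra of functions is $\Jac(W)$, which is free of rank $\mu$ over $R$. Since completion is faithfully flat, part 1 follows.

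Let $p$ be a critical point over $s\notin Z$, and let $\xi\ne0$ be a vector in the kernel of the Hessian at $p$. The functional $f\mapsto\xi(f)(p)$ is non-zero and vanishes on the Jacobian ideal, so by part 1 it is non-zero on some $\partial_\phi W$. This means that the functions $\theta_iW$ have independent differentials at $p$ on the total space. Thus $\Crit(W)$ is smooth over $\cM\setminus Z$, and therefore \'etale over a dense open subset. There the critical points are non-degenerate. Finally, the functional $\mathrm{res}(f)=P(f,1)|_{z=0}$ satisfies $\mathrm{res}(\partial_\phi W\,\partial_{\phi'}W)=(\phi,\phi')$, and $\mathrm{res}(f\hess W)=\tr(f)$ by \eqref{eq:trace}. This proves part 2.
\end{proof}

\noindent\textbf{Remark:} Let $X$ be a weak Fano manifold, and choose the $p_a$ as in \cite{RS}, so that all $\deg q_a\ge0$. The restriction of a homogeneous flat potential to $\tau=0$ involves only monomials with $|k|\le1$, and its constant term is zero. It is thus a Laurent polynomial $\sum_if_i(q)w_{b_i}$. This is the model of \cite{RS}, with the mirror map absorbed into the coefficients $f_i$.

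\medskip
Since $W$ and $\omega$ are holomorphic, the theorem yields identities between actual integrals. The volumes of relative cycles, for instance of Lefschetz thimbles, satisfy the equations of the second structure connection.

\begin{corollary}
Let $W$ be a convergent flat potential, let $\rho\ge1$, and let $\varepsilon$ be small. Let $\Gamma_{s,t}$ be a continuous family of compact $n$-chains in the fibres of $U_{\rho,\varepsilon}$ with boundary in $\{W=t\}$. Here $(s,t)$ varies in an open set on which $s\notin Z$, $|t|<\rho$, and $t$ is not a critical value. Then $V(s,t)=\int_{\Gamma_{s,t}}\omega$ satisfies
\[
\partial_\phi\partial_{\phi'}V=-\partial_t\partial_{\phi\star\phi'}V\quad(\phi,\phi'\in H),\qquad(\partial_E+t\partial_t)V=0 .
\]
\end{corollary}
\begin{proof}
Put $\Per(f)=\int_\Gamma B(f)\,\omega$. We need this for finitely many convergent $f$ only, so one $\varepsilon$ suffices. If $f$ is exact, then by propositions \ref{prop:division} and \ref{prop:Borel} the form $B(f)\omega$ has a holomorphic primitive that vanishes on $\{W=t\}$, and hence $\Per(f)=0$. As $B(zf)$ vanishes on the boundary of $\Gamma$, we have
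\[
\partial_\phi\Per(zf)=\Per(z\nabla_\phi f),\qquad\partial_t\Per(zf)=-\Per(f).
\]
The relation $z\nabla_\phi z\nabla_{\phi'}[1]=z\nabla_{\phi\star\phi'}[1]$ gives $\partial_\phi\partial_{\phi'}\Per(z^2)=\partial_{\phi\star\phi'}\Per(z)$. Applying $\partial_t^2$ yields the first equation. The relation $z\nabla_E[1]=[W]$ gives $\partial_E\Per(z)=\Per(z)+tV$. Applying $\partial_t$ yields the second.
\end{proof}

\section{Constant terms and Laurent polynomials}\label{sec:ct}

Flatness is a condition on all $\mu$ components of $I_W$. We show that it can be read off from the single component $\pi_W(1)$, the period over the compact torus. We then show that infinitely many monomials are unavoidable in theorem \ref{theo:main}.

\subsection{The constant terms determine the potential}

\begin{theorem}\label{theo:ct}
Let $W,W'$ be potentials with $\ct(W^l)=\ct(W'^{\,l})$ for all $l\ge1$. Assume one of the following.
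\begin{enumerate}
\item[(a)] $X$ is a manifold.
\item[(b)] $W$ is flat, and $W'\equiv W$ modulo $(q_1,\dots,q_r)+\fm^2$.
\end{enumerate}
Then $W$ and $W'$ are equivalent. If both are convergent, they are analytically equivalent.
\end{theorem}

The converse holds by theorem \ref{theo:class}. For orbifolds some normalization such as (b) is needed, because multiplying the $x_i$ by roots of unity may preserve $W_0$ and act non-trivially on the twisted sectors. The proof of the theorem uses two lemmas.

\begin{lemma}\label{lem:reduced}
In both cases, $\Jac(W)$ is reduced and is generated as an $R$-algebra by the $\partial_jW$.
\end{lemma}
\begin{proof}
In case (b), the Kodaira-Spencer map identifies $\Jac(W)$ with the quantum cohomology, which is free over $R$ and generically semisimple by theorem \ref{theo:main}.

In case (a), the class of $\partial_aW$ in $H$ is $p_a$. The $p_a$ generate $H$, so the second claim follows from Nakayama's lemma. For the first claim we rescale the generators by units (compare \cite{Sm}). Write $W=\sum_kc_kw_k$. The $\Psi_i(k)$ are integers, so we can put
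\[
u_i=\sum_k\Psi_i(k)\,c_k\,w_{k-b_i}\in1+\fm A .
\]
Then $\xi(W)=\sum_i(\xi\cdot b_i)u_iw_{b_i}$ for constant $\xi$. The assignment $w_k\mapsto w_k\prod_iu_i^{\Psi_i(k)}$, $q^d\mapsto q^d\prod_iu_i^{d_i}$, with the other parameters fixed, respects the relations of $A$. It defines a continuous ring endomorphism that is the identity on the $\fm$-adic associated graded ring, hence an automorphism. It maps the Jacobian ideal of $W_0$ onto that of $W$. So we may assume $W=W_0$.

The ring $\Jac(W_0)$ is the $\fm$-adic completion of a finitely generated algebra. After inverting $q_1\cdots q_r$, that algebra becomes the quotient of $\C[w_{b_1}^{\pm1},\dots,w_{b_m}^{\pm1},s_{r+1},\dots,s_\ell]$ by linear forms, which is regular. By excellence, $\Jac(W_0)[(q_1\cdots q_r)^{-1}]$ is regular. It contains $\Jac(W_0)$, as the latter is free over $R$.
\end{proof}

\begin{lemma}\label{lem:injective}
In both cases, $\pi_W:G_W\to R\br{z^{\pm1}}$ is injective.
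\end{lemma}
\begin{proof}
Let $G'$ be the kernel. It is stable under the $z\nabla_j$, and $G_W/G'$ is torsion free and non-zero. Let $O$ be the localization of the noetherian domain $R\br z=\C[z][[s]]$ at the prime ideal $(z)$. It is a discrete valuation ring, so $G'\otimes O$ is a direct summand of $G_W\otimes O$. By lemma \ref{lem:reduced}, its reduction modulo $z$ is an ideal in the product of fields $\Jac(W)\otimes\Frac R$. Lemma \ref{lem:Loc} gives
\[
z\partial_jP(f,g)=P(f,z\nabla_jg)-P(z\nabla_jf,g).
\]
So the perfect pairing $P|_{z=0}$ is invariant under multiplication, and hence non-degenerate on every ideal of that product of fields. Consequently there is an orthogonal projector $\Pi\in\End(G_W)\otimes O$ onto $G'\otimes O$, and it commutes with the $z\nabla_j$. We claim that $\Pi$ has no pole at the point $z=s=0$.

The matrix $\Loc_W\Pi\Loc_W^{-1}$ has entries in $\C(z)((s_1))\cdots((s_\ell))$, and it is killed by all the operators $z\partial_j+\operatorname{ad}p_j$. Since $\operatorname{ad}p_j$ is nilpotent, a comparison of coefficients shows that this matrix does not depend on $s$. Thus $\Pi$ has entries in $\C(z)[[s]]$.

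Now let $\mathfrak a$ be the ideal of all $f\in R\br z$ with $f\Pi\in\End(G_W)$. As $\Pi$ is defined over $O$, this ideal is not contained in $(z)$, and $zf\in\mathfrak a$ implies $f\in\mathfrak a$. The identity $[z\nabla_j,f\Pi]=z(\partial_jf)\Pi$ then shows that $\mathfrak a$ is stable under all $s_j\partial_{s_j}$. Like every ideal of $R\br z$, it is $\fm$-adically closed. So it contains each term $f_\nu(z)s^\nu$ of each of its elements, and some such term has $f_\nu(0)\ne0$. Because the entries of $\Pi$ are power series in $s$, already $f_\nu(z)\in\mathfrak a$. This proves the claim.

The value of $\Pi$ at $z=s=0$ is an idempotent endomorphism of $H$ that commutes with all multiplications. As $H$ is local, it is $0$ or $1$. Its trace is the rank of $G'$, which is less than $\mu$. Hence $G'=0$.
\end{proof}

\begin{proof}[Proof of the theorem]
There are polynomials $Q_0,\dots,Q_{\mu-1}$ in the operators $z\nabla_j$, with constant coefficients, such that
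\[
\Loc_W(Q_\alpha[1])\equiv\Loc_{W'}(Q_\alpha[1])\equiv T_\alpha\quad\text{modulo }\fm .
\]
In case (a) we write $T_\alpha$ as a polynomial in the $p_a$, and in case (b) we take $Q_\alpha=z\nabla_{T_\alpha}$. The $Q_\alpha[1]$ form bases of $G_{W'}$ and of $G_W$. Let $\iota:G_{W'}\to G_W$ be the isomorphism that matches them. The maps $\pi_W$ and $\pi_{W'}$ agree on $[1]$ by hypothesis, and both transform $z\nabla_j$ into $z\partial_j$. Therefore $\pi_W\circ\iota=\pi_{W'}$. By lemma \ref{lem:injective}, $\iota$ sends $[1]$ to $[1]$ and commutes with the $z\nabla_j$. As in the proof of that lemma, $\Loc_W\circ\,\iota\circ\Loc_{W'}^{-1}$ does not depend on $s$. It is the identity modulo $\fm$, so it is the identity. Thus $I_W=I_{W'}$, and theorem \ref{theo:class} applies.
\end{proof}

\begin{corollary}\label{cor:period}
Let $X$ be a projective toric manifold. A potential $W$ over $\cM$ is flat if and only if $\ct(e^{W/z})$ equals the big quantum period $(S(\tau)T_0,[\mathrm{pt}])$. In that case $W$ is equivalent to a convergent potential.
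\end{corollary}
\begin{proof}
Compare $W$ with the potential of theorem \ref{theo:main}, using theorem \ref{theo:ct}.
\end{proof}

Period formulas of this type are known for disc potentials of monotone tori \cite{To} and, with logarithmic invariants, for bulk-deformed potentials of toric Fano surfaces \cite{HLZ}. This suggests the following.

\begin{question}\label{quest}
Is the bulk-deformed disc potential \cite{FOOO} of a projective toric manifold flat, for a suitable choice of perturbations?
\end{question}

Here is a check outside the weak Fano range. For the Hirzebruch surface $\mathbb F_3$, number the rays so that $b_1+b_3=3b_4$, and let $d=(1,0,1,-3)$. By \eqref{eq:Loc}, the coefficient of $q^d$ in $I_{W_0}$ is $2D_4+5[\mathrm{pt}]/z$. It is cancelled by adding $q^d(2w_{b_4}^2+w_{b_1}w_{b_4})$ to $W_0$, and this is the correction that Auroux \cite{Au} obtained by counting discs.

\subsection{Flat potentials are not Laurent polynomials}

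\begin{theorem}\label{theo:Laurent}
A projective toric orbifold has a flat potential that involves only finitely many $w_k$ if and only if $n=1$.
\end{theorem}
\begin{proof}
If $n=1$, all coordinates of $\cM$ have non-negative degree. A homogeneous flat potential then involves only the $w_k$ with $|k|\le1$.

Let $n\ge2$, and suppose that $W$ is flat and involves only finitely many $w_k$. Then $W$ is a Laurent polynomial in $x$ over a subfield $K\subset\Frac R$ that is finitely generated over $\Q$. The quotient of $K(z)[x^{\pm1}]$ by the elements $z\dv\xi+\xi(W)$ has finite dimension over $K(z)$. Let $L\in K[z]\br{z\partial_z}$ be a non-zero operator of minimal order that kills the class of $1$, where $z\partial_z$ acts as $z\nabla_z$. After clearing denominators this relation holds in $G_W$. By lemma \ref{lem:Loc}, 1., $L$ then kills every component of $z^{-c_1}z^{\Gr}I_W$.

Let $T_\alpha$ be the basis vector of degree $n$. As $n\ge2$, the variable $\tau^\alpha$ is one of the coordinates of $\cM$. Since $I_W=T_0+\tau/z+O(z^{-2})$, the $T_\alpha$-component of $z^{-c_1}z^{\Gr}I_W$ is
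\[
\tau^\alpha z^{n-1}+\big(\text{terms }z^j(\log z)^i\text{ with }j\le n-2\big).
\]
Hence $n-1$ is a root of the indicial polynomial of $L$ at $z=\infty$.

Now embed $K$ into $\C$. The connection above is the Fourier-Laplace transform of the regular Gau\ss-Manin system of $W$, so it has a regular singularity at $z=\infty$ \cite[chapter V]{Sa}. Thus $L$ has a solution that is asymptotic to $z^{n-1}$ as $z\to+\infty$. We obtain a contradiction by showing that all solutions are $O((\log z)^n)$.

By the duality between twisted de Rham cohomology and rapid decay homology \cite{HR}, the solutions for $z>0$ are linear combinations of integrals $\int_\Gamma e^{W/z}\omega$. Here $\Gamma$ consists of a compact chain with boundary in $W^{-1}(-c)$, for $c\gg0$, together with the transport of this boundary over $(-\infty,-c]$. By semialgebraic triviality \cite{Ha} we may take $\Gamma$ semialgebraic, with $\Gamma_u=\Gamma\cap\{|W|\le u\}$ compact for all $u$. The maximum of the $|x_i|^{\pm1}$ on $\Gamma_u$ is a semialgebraic function of $u$, so it grows at most polynomially.

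Expand $\omega=\bigwedge_i(d\log|x_i|+\sqrt{-1}\,d\arg x_i)$ into $2^n$ terms. Each term is, up to a constant, the pull-back of the invariant volume form under a semialgebraic map from $\Gamma$ to a product of half-lines and circles. The finite fibres of such a map have bounded cardinality, and almost all fibres are finite. The image of $\Gamma_u$ has volume $O((\log u)^n)$. The area formula gives $\int_{\Gamma_u}|\omega|=O((\log u)^n)$, and therefore $\int_\Gamma|e^{W/z}\omega|=O((\log z)^n)$.
\end{proof}

\end{document}
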